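\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\disc}{disc}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\title[Rational points in polynomial time]{Searching for rational points on hyperelliptic curves in polynomial time}
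\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a deterministic algorithm that lists the rational points with at most $n$ digits on a hyperelliptic curve $C/\Q$ of genus at least $2$ in time $c(C)\,n^{\kappa}$. The exponent $\kappa$ is an absolute constant, independent of the genus and of the Mordell--Weil rank. The algorithm is unconditional and needs no information about the Mordell--Weil group. The same holds for every curve with an \'etale cover that dominates a hyperelliptic curve, for example for all superelliptic curves of genus at least $2$.
\end{abstract}

\maketitle

\section{Introduction}

How long does it take to find all rational points with at most $n$ digits on a curve $y^2=f(x)$ of genus at least $2$? Here a rational number has \emph{at most $n$ digits} if its numerator and denominator are bounded by $H=2^n$. Sieving takes time $H^{2+o(1)}$, and the lattice method of Elkies \cite[\S2.4]{Elk} takes time $O_{f,\varepsilon}(H^{1+\varepsilon})$. A fixed covering collection, as in \cite{BS09}, lowers the exponent of $H$ further, but the time remains exponential in $n$.

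The standard way to reach large $n$ passes through the Jacobian. Once generators of the Mordell--Weil group are known, one can enumerate lattice points or run the Mordell--Weil sieve \cite{BS10,BMSST,Sto}. This is one of the motivations for the algorithms of Holmes \cite{Hol}, M\"uller \cite{Mul} and van Bommel, Holmes and M\"uller \cite{BHM} for N\'eron--Tate heights. However, no procedure for finding the generators is known to terminate. Even when they are given, a lattice of rank $r$ has about $n^{r/2}$ points in the relevant range.

We show that the search can be done in polynomial time without the Mordell--Weil group, and with an exponent that does not depend on the curve. Write $\|f\|$ for the largest absolute value of a coefficient of $f$.

\begin{thm}\label{thm:main}
There are an absolute constant $\kappa$ and a deterministic algorithm with the following property. Given a squarefree $f\in\Z[x]$ of degree $d\ge5$ and an integer $n\ge16$, it lists all $(x,y)\in\Q^2$ such that $y^2=f(x)$ and $x$ has at most $n$ digits. It uses at most
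\[
\exp(s^{\kappa})\cdot n^{\kappa(1+s/\log\log n)}
\]
bit operations, where $s=d\log(d\|f\|)$. In particular the running time is at most $\exp\exp(O(s))\cdot n^{2\kappa}$.
\end{thm}

Say that a curve $X$ \emph{lies over a hyperelliptic curve} if some connected finite \'etale cover of $X_{\Qb}$ maps onto a hyperelliptic curve of genus at least $2$. Poonen \cite{Poo} proved this for every curve of genus at least $2$ that is geometrically a Galois cover of $\mathbb{P}^1$ with solvable group.

\begin{thm}\label{thm:general}
There are an absolute constant $\kappa$ and a deterministic algorithm with the following property. Given a smooth projective geometrically irreducible curve $X/\Q$ that lies over a hyperelliptic curve, a nonconstant $x\in\Q(X)$ and an integer $n\ge16$, it lists all $P\in X(\Q)$ such that $x(P)$ has at most $n$ digits. It uses at most $c(X,x)\,n^{\kappa}$ bit operations.
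\end{thm}

For any one curve, Faltings' theorem shows that the answer could be read from a finite table, but it gives no way to produce the table. In both theorems a single algorithm takes the curve as part of its input.

The method is descent. We construct $n^{O(1)}$ covers of the curve, of degree larger than $n$, such that each rational point lifts to one of them. On a curve of such large degree, lattice reduction finds all points of the required size. The difficulty lies in the cost of listing the covers. Arithmetic in the algebras of degree $M$ that arise costs $\exp(O(M\log M))$. Taking a square root in such an algebra gives a cover of degree at most $2^M$, which is too small by a factor $\log M$ in the exponent. We arrange to take an $R$-th root instead, where $R$ is comparable to a fixed positive power of $M$, without introducing new ramified primes. We then prove that a fixed positive proportion of the $M$ conjugate radicals are independent. The cover therefore has degree $\exp(cM\log M)$ with $c$ bounded below by a positive absolute constant. This absorbs the trivial bound for the class numbers, so no information about Selmer groups is needed.

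Several ingredients are due to others. The idea of raising ramification indices by passing repeatedly through elliptic curves is that of Bogomolov and Tschinkel \cite{BT02,BT05}, and Section~\ref{sec:corr} is an explicit version of it. Ellenberg and Hast \cite{EH} combined such correspondences with Weil restriction to prove finiteness statements by the Chabauty--Kim method. Our last step is the lattice method of Coppersmith \cite{Cop} and Elkies \cite{Elk}, in the $p$-adic form suggested by Heath-Brown's work \cite{HB}.

We rely on the following deterministic algorithms.
\begin{enumerate}
\item[(a)] Polynomials in a bounded number of variables over a number field can be factored in polynomial time \cite{LLL,AKL}.
\item[(b)] In a subgroup of index $I$ in $\Z^L$ one can find a nonzero vector of length at most $2^{L/4}I^{1/L}$ in polynomial time \cite{LLL}.
\item[(c)] Given an order in a number field and the primes dividing its discriminant, one can find the ring of integers and compute with its ideals in polynomial time. A prime $p$ can be decomposed in time polynomial in $p$ and the size of the field \cite{HWL}.
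\item[(d)] Vectors attaining the successive minima of a lattice of rank $e$ can be found in time $2^{O(e)}$ times a polynomial in the input size \cite{MV}.
\end{enumerate}

\section{A Correspondence after Bogomolov and Tschinkel}\label{sec:corr}

We use the following notation.
\begin{itemize}
\item Implied constants are absolute. The \emph{size} of a polynomial is the length of its dense binary encoding.
\item $h$ is the absolute logarithmic Weil height, and $\rd$ is the root discriminant.
\item $S$ is a finite set of primes containing $2$ and $3$, and $\Q_S\subset\Qb$ is the maximal extension of $\Q$ unramified at the primes outside $S$.
\item A valuation $v$ of $\Qb$ above a prime $p$ is normalised by $v(p)=1$. It is \emph{good} if $p\notin S$.
\item $E$ is the elliptic curve $V^2=U^3+4U$.
\end{itemize}
An element $\gamma\in\Q_S^{*}$ is \emph{$q$-divisible} if $v(\gamma)\in q\Z$ for all good $v$. If $q$ is a power of $2$, the $q$-th roots of a $q$-divisible element lie in $\Q_S$.

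The curve $E$ has good reduction outside $2$. It is the smooth model of $w^2=z^4-1$, by means of
\begin{equation}\label{eq:E}
U=\frac{2(z+1)}{z-1},\qquad V=\frac{4w}{(z-1)^2},
\end{equation}
and $\omega=dz/w$ is an invariant differential.

Let $\lambda\ne0,1$ lie in an algebraically closed field of characteristic $0$, and let $k\ge1$. A \emph{chain of length $k$ above $\lambda$} is a tuple $(\iota,z_0,\dots,z_k)$ with
\begin{equation}\label{eq:chain}
\iota^2=-1,\qquad z_0^4=\lambda,\qquad z_{j+1}^4=\frac{2(z_j^2-1)}{(z_j+\iota)^2}\quad(0\le j<k).
\end{equation}
The last equation is equivalent to
\begin{equation}\label{eq:square}
z_{j+1}^4-1=w_{j+1}^2,\qquad\text{where}\quad w_{j+1}=\frac{z_j-\iota}{z_j+\iota}.
\end{equation}
By induction $z_j^4\ne0,1$ for all $j$. The \emph{end} of the chain is the point $\phi$ of $E$ with $(z,w)=(z_k,w_k)$. It does not lie in $E[2]$.

\begin{lem}\label{lem:double}
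Suppose that $\lambda$ and $\lambda-1$ are $4$-divisible. Then every chain of length $k$ above $\lambda$ has entries in $\Q_S$, and $V(\phi)$ is $2^k$-divisible.
\end{lem}

\begin{proof}
We show by induction that $z_j\in\Q_S$ and that $(z_j-\zeta)/(z_j-\zeta')$ is $2^{j+2}$-divisible for all $\zeta,\zeta'\in\mu_4$. At a good $v$ the elements of $\mu_4$ have distinct reductions. So for the second assertion it is enough to show that $v(z_j-\zeta)\in2^{j+2}\Z$ whenever this valuation is positive. In that case it equals $v(z_j^4-1)$.

For $j=0$ both assertions follow from the hypothesis. If they hold for $j$, then $z_{j+1}^4$ is $4$-divisible by \eqref{eq:chain}, and $z_{j+1}^4-1$ is $2^{j+3}$-divisible by \eqref{eq:square}. This completes the induction. Finally, $V(\phi)^2=16\prod_{\zeta\in\mu_4}\bigl((z_k-\zeta)/(z_k-1)\bigr)$.
\end{proof}

Now let $X/\Q$ be a smooth projective geometrically irreducible curve and let $x\in\Q(X)$ be nonconstant. Let $\cP\subset X(\Q)$ be a set of points at which $x$ is finite; these are the points we are looking for. Let $\cK\supset\Qb$ be an algebraic closure of $\Q(X)$. Conjugates in $\cK$ are taken over $\Q(X)$.

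\begin{df}
Let $s\ge2$. A \emph{seed of size $s$} for $(X,x,\cP)$ consists of a nonconstant $\lambda\in\cK$, a set $S$ as above, and a list $\cF$ of number fields, subject to three conditions.
\begin{enumerate}
\item[(S1)] The fields $\Q(x)\subset\Q(X)\subset\Q(X)(\lambda)$, the element $\lambda$ and the list $\cF$ are described by polynomials of total size $s^{O(1)}$. We have $\sum_{p\in S}\log p=O(s)$, and $\log\rd(K)=O(s)$ for all $K\in\cF$.
\item[(S2)] The field generated over $\Qb(X)$ by the conjugates of $\lambda$ has a degree whose odd part is at most $s$.
\item[(S3)] The extension $\Q(X)(\lambda)/\Q(X)$ is unramified above every $P\in\cP$. At each point above $P$, the values of $\lambda$ and $\lambda-1$ are $4$-divisible. The residue field at that point embeds in a subfield of $\Q_S$ that is obtained from a member of $\cF$ by at most three quadratic extensions.
\end{enumerate}
The constants in (S1) are fixed, and large enough for Proposition~\ref{prop:seed}.
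\end{df}

The algorithm has five steps.
\begin{enumerate}
\item Find a seed (Section~\ref{sec:seed}).
\item Choose a chain above $\lambda$ whose end has many essentially different conjugates (Section~\ref{sec:chain}).
\item Divide these conjugates by a power of $3$ on $E$, and obtain a Kummer extension of large degree (Section~\ref{sec:kummer}).
\item List the twists of this extension that can occur at a point of $\cP$ (Section~\ref{sec:twists}).
\item Turn each twist into plane curves of large degree, and find their small rational points (Section~\ref{sec:points}).
\end{enumerate}
The parameters are chosen in Section~\ref{sec:time}, where both theorems are proved.

\section{Step 1: Finding a Seed}\label{sec:seed}

Let $b_0,\dots,b_4$ be distinct roots of $f$. Put $\tau=x-b_0$ and, for $1\le j\le4$,
\begin{equation}\label{eq:u}
a_j=\frac1{b_0-b_j},\qquad u_j^2=\frac{x-b_j}{b_0-b_j}=1+a_j\tau .
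\end{equation}
Let $\lambda$ be the cross-ratio of the $u_j$, so that
\begin{equation}\label{eq:lambda}
\lambda=\frac{(u_1-u_3)(u_2-u_4)}{(u_1-u_4)(u_2-u_3)},\qquad
\lambda-1=\frac{(u_1-u_2)(u_3-u_4)}{(u_1-u_4)(u_2-u_3)}.
\end{equation}

\begin{lem}\label{lem:cross}
Suppose that $f\in\Q_S[x]$ is integral at all good valuations, with unit leading coefficient and unit discriminant. Give $x$ a value in $\Q_S$ for which $f(x)\in\Q_S^{*2}$. Then, for every choice of the square roots, the ratios $u_j/u_4$ lie in $\Q_S$, and $\lambda$ and $\lambda-1$ are $4$-divisible.
\end{lem}

\begin{proof}
The roots of $f$ lie in $\Q_S$. Let $v$ be good. The roots are integral at $v$ and their differences are units, so the $a_j$ and their differences are units. If $v(x)\ge0$, then at most one root $b$ has $v(x-b)\ne0$, and this valuation equals the even integer $v(f(x))$. If $v(x)<0$, then all the $v(x-b)$ are equal. Hence $u_j^2/u_4^2$ is $2$-divisible.

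For $j\ne l$ we have
\[
(u_j-u_l)(u_j+u_l)=(a_j-a_l)\tau\ne0 .
\]
If $v(\tau)\le0$, then both factors on the left have valuation at least $v(\tau)/2$, hence exactly $v(\tau)/2$. So $\lambda$ and $\lambda-1$ are units.

If $v(\tau)>0$, then each $u_j$ reduces to $1$ or $-1$. The valuation $v(u_j-u_l)$ is $v(\tau)$ if the two signs agree, and $0$ otherwise. The three products in \eqref{eq:lambda} therefore have equal valuations, unless exactly two of the signs are positive. In that case their valuations are $2v(\tau),0,0$ in some order. Since $v(\tau)$ is even, the lemma follows.
\end{proof}

\begin{prop}\label{prop:seed}
\textup{(i)} Let $f$ and $s$ be as in Theorem~\ref{thm:main}. Let $X=\mathbb{P}^1$ and $\cP=\{x\in\Q: f(x)\in\Q^{*2}\}$. Then a seed of size $s$ can be computed in time $\exp(s^{O(1)})$.

\textup{(ii)} Let $X$ and $x$ be as in Theorem~\ref{thm:general}. Then one can compute a finite subset of $X(\Q)$ and a seed for its complement $\cP$.
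\end{prop}

\begin{proof}
(i) Take the function $\lambda$ of \eqref{eq:lambda}. Let $S$ consist of $2$, $3$ and the primes dividing $\disc f$ or the leading coefficient. Let $\cF$ consist of the field $\Q(b_0,\dots,b_4)$.

The $u_j^2$ are independent modulo squares in $\Qb(x)$, so every pattern of signs occurs at some place above $x=b_0$. The computation in the lemma then shows that $\lambda$ has a zero, so it is nonconstant.

We have $\log|\disc f|=O(s)$. The discriminant of $\Q(b_j)$ divides $\disc f$, and the root discriminant of a compositum is at most the product of the root discriminants. Together with (a), this gives (S1). The degree in (S2) is a power of $2$. Every conjugate of $\lambda$ is again of the form \eqref{eq:lambda}, and $\lambda$ is a rational function of the three ratios $u_j/u_4$. So (S3) follows from Lemma~\ref{lem:cross}.

(ii) By exhaustive search, find a number field $K$, a finite \'etale map $Z\to X_K$ with $Z$ geometrically connected, and a nonconstant map from $Z$ to a curve $\eta^2=f(\xi)$ over $K$ of genus at least $2$. The search ends by hypothesis. Choose $S$ so that $K\subset\Q_S$, so that $f$ satisfies the hypotheses of Lemma~\ref{lem:cross}, and so that $Z\to X_K$ extends to a finite \'etale map of projective models outside $S$. Define $\lambda$ by \eqref{eq:u} and \eqref{eq:lambda} with $\xi$ in place of $x$.

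Remove from $X(\Q)$ the poles of $x$ and the points lying below a zero or pole of a conjugate of $f(\xi)$. For every remaining $P$, the points above $P$ on $Z$ and on its conjugates are defined over $\Q_S$, by the Chevalley--Weil argument. Thus Lemma~\ref{lem:cross} applies to them. The residue fields in (S3) lie in $\Q_S$ and have bounded degree. By Hermite's theorem they belong to a computable finite list, which we take for $\cF$. Conditions (S1) and (S2) hold once $s$ is large enough in terms of these data.
\end{proof}

\section{Step 2: Choosing the Chain}\label{sec:chain}

Fix a seed and an integer $k\ge1$, and put $R=2^k$. Let $\phi\in E(\cK)$ be the end of a chain of length $k$ above $\lambda$. It is nonconstant. Let $\Sigma$ be the set of its conjugates. Call two members of $\Sigma$ \emph{equivalent} if the pull-backs of $\omega$ along them are proportional over $\Qb$. Put
\[
D=\#\Sigma,\qquad D'=\text{the number of equivalence classes in }\Sigma .
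\]
All classes have the same cardinality $D/D'$. If $\phi^*\omega=u\,dx$, then $D'$ is the degree of $u^{-1}du/dx$ over $\Q(X)$. There are $O(R^2)$ chains above $\lambda$, and each generates a field of degree $(sR)^{O(1)}$ over $\Q(x)$. So we can compute $D$ and $D'$ for all of them in time $\exp((sR)^{O(1)})$. The algorithm selects a chain for which $D/D'$ is least.

The next proposition is used only for the running time. It is the reason why the exponent does not depend on the curve.

\begin{prop}\label{prop:classes}
There is an integer $k_0$, depending on the seed, such that for every $k\ge k_0$ some chain has $D/D'=O(1)$. For the seeds of Proposition~\ref{prop:seed}\textup{(i)}, the integer $k_0$ is an absolute constant.
\end{prop}

\begin{proof}
Consider the nontrivial valuations $\nu$ of $\cK$ that are trivial on $\Qb$, normalised to have value group $\Z$ on $\Qb(X)$. Each embeds $\cK$ in a field of Puiseux series. We write $\equiv$ for equality of values at $\nu$. For a nonconstant $\cK$-point $u$ of a smooth projective curve, let $e(u)$ be the valuation of the pull-back of a local parameter at the value of $u$. Equivalent members of $\Sigma$ have the same $e$.

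Let $e_1$ and $e_2$ be the maxima of $\nu(\lambda'-1)$ and of $e(\lambda')$, over all $\nu$ and all conjugates $\lambda'$ of $\lambda$. Fix $\nu$ with $\nu(\lambda-1)=e_1$. Call a chain \emph{special} if $z_j\equiv\iota$ for all $j<k$. By \eqref{eq:square} there is a special chain above $\lambda$. Let $\phi$ be its end. Let $\phi'$ be the end of a conjugate chain, above $\lambda'$, with
\[
\phi'^*\omega=\alpha\,\phi^*\omega,\qquad\alpha\in\Qb^* .
\]
We must bound the number of possibilities for $\phi'$.

\emph{The chain of $\phi'$ is special.} For any chain above a conjugate of $\lambda$, put $t_j=z_j^4-1$. If $z_j\equiv\iota$, then $z_j=\iota(1+t_j)^{1/4}$, and \eqref{eq:square} gives
\begin{equation}\label{eq:psi}
t_{j+1}=\psi(t_j),\qquad
\psi(t)=\left(\frac{(1+t)^{1/4}-1}{(1+t)^{1/4}+1}\right)^2=\frac{t^2}{64}+\cdots .
\end{equation}
The function $w$ is a local parameter on $E$ at its zeros, which are the points of $E[2]$. So the end of a special chain has $e=\nu(w_k)=2^{k-1}\nu(t_0)$. In particular $e(\phi')=e(\phi)=2^{k-1}e_1$.

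Suppose that a chain is not special, and let $j<k$ be the first index with $z_j\not\equiv\iota$. By \eqref{eq:square}, no later $z_l$ has its value in $\mu_4$. The function $2(z^2-1)/(z+\iota)^2$ is ramified only at $\pm\iota$. It has simple zeros at $\pm1$ and a double pole at $-\iota$. Hence $e(z_{l+1})\le e(z_l)$ for all $l\ge j$, and $e(z_{j+1})\le e(z_j)/2$ if the value of $z_j$ is in $\mu_4$. The end of the chain has $e\le e(z_k)$. This is at most $e_2$ if $j=0$, and at most $2^{j-1}\nu(t_0)\le2^{k-2}e_1$ if $j\ge1$. So the chain of $\phi'$ is special as soon as $2^{k-1}e_1>e_2$.

\emph{The constant $\alpha$ lies in a fixed finite set.} Let $\beta(t)=t/64+\cdots$ be the B\"ottcher coordinate of $\psi$, that is, the power series with $\beta(\psi(t))=\beta(t)^2$. The coefficients of $\psi$ lie in $\Z[1/2]$. Solving recursively shows that the same holds for $\beta$.

Near a zero of $w$ we have $\omega=dw/(2z^3)=\frac12\zeta(1+w^2)^{-3/4}dw$ with $\zeta\in\mu_4$. Put
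\[
\ell(t)=\left(\int_0^{\sqrt t}(1+w^2)^{-3/4}\,dw\right)^2=t-\frac12t^2+\frac{13}{40}t^3+\cdots,
\]
and write $\ell=\cG\circ\beta$. Then $\cG(t)=64t+\cdots$, and $\cG$ is not linear because $13/40\notin\Z[1/2]$. Fix $j_1>1$ such that $t^{j_1}$ occurs in $\cG$.

Integrating and squaring the relation between the differentials gives $\ell(t_k')=\pm\alpha^2\ell(t_k)$. Put $B=\beta(\lambda-1)$ and $B'=\beta(\lambda'-1)$. By \eqref{eq:psi}, the relation becomes
\begin{equation}\label{eq:G}
\cG(B'^R)=\pm\alpha^2\,\cG(B^R).
\end{equation}
It follows that $B'/B$ differs from a nonzero constant by a series of valuation at least $Re_1$. There are only finitely many possibilities for $B'/B$, and they do not depend on $k$. So for large $k$ the ratio $B'/B$ is constant. Then \eqref{eq:G} says that $\cG(\gamma t)=\gamma\,\cG(t)$ with $\gamma=\pm\alpha^2$. Hence $\gamma^{j_1-1}=1$, and so $\alpha^{4(j_1-1)}=1$.

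The point $\phi'$ is determined by $\phi'^*\omega$ and by its value at $\nu$, which lies in $E[2]$. Thus $D/D'\le16(j_1-1)$.

\emph{Uniformity.} Take the seed of Proposition~\ref{prop:seed}(i). The function $\lambda$ has bounded degree on the curve \eqref{eq:u}, so $e_2=O(1)$. The proof of Lemma~\ref{lem:cross} applies to $\nu$ in place of $v$. It shows that a conjugate of $\lambda$ has the value $1$ exactly where its $\tau$ vanishes and $u_1\equiv u_2\equiv-u_3\equiv-u_4$. So $e_1=2$, and $\lambda$ and $\lambda'$ involve the same root $b_0$.

By \eqref{eq:lambda}, $\lambda-1$ is $(a_1-a_2)(a_3-a_4)\tau^2$ times a universal series in $\Q[a_1,\dots,a_4][[\tau]]$ whose constant term lies in $\Q^*$. Hence $B$ is a constant multiple of
\[
\tau^2\Bigl(1+\sum_{j\ge1}B_j(a_1,\dots,a_4)\tau^j\Bigr)
\]
for universal polynomials $B_j$. The same holds for $B'$, with parameters $a'_1,\dots,a'_4$. By Hilbert's basis theorem, the ideal of $\Q[a,a']$ generated by all the $B_j(a)-B_j(a')$ is generated by those with $j\le j_0$, for an absolute $j_0$. So $B'/B$ is constant as soon as $2R>j_0$.
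\end{proof}

\section{Step 3: Constructing the Kummer Extension}\label{sec:kummer}

Let $m$ be a power of $3$ with
\begin{equation}\label{eq:m}
m\ge(sR)^{c_1}.
\end{equation}
The absolute constant $c_1$ is taken so large that each of the finitely many quantities denoted by $(sR)^{O(1)}$ is at most $m$. Put
\[
\cQ=\{Q\in E(\cK): mQ\in\Sigma\},\qquad M=\#\cQ=Dm^2,\qquad g_Q=V(Q).
\]
Then $s,R,D\le m$ and $M\le m^3$. Let $\cL$ be the field generated over $\Qb(X)$ by all conjugates of the chosen chain, and let $\Omega=\cL(\cQ)$.

\subsection{The degree}

\begin{prop}\label{prop:degree}
The extension of $\Omega$ generated by the $R$-th roots of all the $g_Q$ has degree at least
\[
N=R^{D'm^2/2}.
\]
\end{prop}

\begin{proof}
The field $\Omega$ contains all roots of unity, and $R$ is a power of $2$. So elements that are independent modulo squares are independent modulo $R$-th powers. By Kummer theory it is enough to show that the $g_Q$ span a subspace of $\Omega^*/\Omega^{*2}$ of dimension at least $D'm^2/2$.

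The chain has $(sR)^{O(1)}$ conjugates, so $\log[\cL:\Qb(X)]\le(sR)^{O(1)}$. By (S2) and \eqref{eq:chain}, the odd part of this degree is at most $s$. Let $\Gamma=\Gal(\Omega/\cL)$. Each $\phi\in\Sigma$ gives a homomorphism
\[
\pi_\phi:\Gamma\to E[m],\qquad\sigma\mapsto\sigma Q-Q\quad(mQ=\phi).
\]
Together these are injective, so $\Gamma$ is an abelian $3$-group.

\emph{One conjugate.} Fix $\phi\in\Sigma$ and $Q$ with $mQ=\phi$. Define
\[
\epsilon_\phi:\F_2[E[m]]\to\Omega^*/\Omega^{*2},\qquad A\mapsto g_{Q+A}.
\]
This map is $\Gamma$-equivariant, where $\Gamma$ acts on the source through $\pi_\phi$. The function $V(\,\cdot+A)$ on $E$ has odd order exactly at the points of $E[2]-A$. These sets are pairwise disjoint, as $m$ is odd. So the $g_{Q+A}$ are independent modulo squares in $\Qb(Q)\cong\Qb(E)$.

A product of them that is a square in $\Omega$ is already a square in $\cL(Q)$, since $\Gamma$ has odd order. Therefore
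\[
\#\ker\epsilon_\phi\le[\cL(Q):\Qb(Q)]\le[\cL:\Qb(\phi)].
\]
As $[\Qb(X)(\phi):\Qb(\phi)]\le(sR)^{O(1)}$, we obtain
\begin{equation}\label{eq:kernel}
\dim\ker\epsilon_\phi\le(sR)^{O(1)}.
\end{equation}

\emph{Two conjugates.} Let $\phi,\phi'\in\Sigma$ be inequivalent. We claim that
\begin{equation}\label{eq:index}
[E[m]^2:(\pi_\phi,\pi_{\phi'})(\Gamma)]\le(sR)^{O(1)}.
\end{equation}
Choose conjugate chains with ends $\phi$ and $\phi'$. Let $Z$ be the smooth projective curve whose function field they generate over $\Qb(X)$. The maps $\phi,\phi':Z\to E$ have degree $(sR)^{O(1)}$. Their differentials are independent, so the image of $\Phi=(\phi,\phi'):Z\to E^2$ is not a translate of an elliptic curve. Thus, over $\mathbb{C}$, the image of the fundamental group of $Z$ has finite index $I$ in that of $E^2$.

The map $\Phi$ lifts to the corresponding cover of $E^2$, an abelian surface of degree $I$ over $E^2$. Let $Z'$ be the push-forward of $Z$ to this surface. The pull-back of $\Phi_*Z$ is a sum of $I$ translates of $Z'$, so $(\Phi_*Z)^2=I\cdot Z'^2$. Here $Z'^2$ is a positive even integer. The Hodge index theorem gives $(\Phi_*Z)^2\le2\deg\phi\deg\phi'$. Hence $I\le\deg\phi\deg\phi'$.

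So the Galois group over $\Qb(Z)$ of the $m$-division points of $\phi$ and $\phi'$ has index at most $I$ in $E[m]^2$. Passing from $\Qb(Z)$ to $\cL$ multiplies the index by a power of $3$ dividing $[\cL:\Qb(X)]$, which is at most $s$. This proves \eqref{eq:index}.

\emph{All conjugates.} Choose representatives $\phi_1,\dots,\phi_{D'}$ of the equivalence classes, and extend scalars to $\overline{\F}_2$. The source of $\epsilon_{\phi_i}$ is a sum of $m^2$ eigenlines, one for each character $\chi$ of $E[m]$. The group $\Gamma$ acts on that line by $\chi\circ\pi_{\phi_i}$. Discard the line if $\chi\circ\pi_{\phi_i}=\chi'\circ\pi_{\phi_j}$ for some $j\ne i$ and some $\chi'$. By \eqref{eq:index}, at most $(sR)^{O(1)}$ lines are discarded for each $i$.

Let $W_i$ be the image of the sum of the remaining lines. By \eqref{eq:kernel},
\[
\dim W_i\ge m^2-(sR)^{O(1)}\ge m^2/2.
\]
Different $W_i$ involve disjoint sets of characters of $\Gamma$, so their sum is direct.
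\end{proof}

\subsection{The fibre at a rational point}

Let $P\in\cP$. Extend evaluation at $P$ from $\Qb(X)$ to a place $u\mapsto u(P)$ of $\cK$. Its inertia group fixes every conjugate of $\lambda$, by (S3). It fixes the conjugate chains, because the radicands in \eqref{eq:chain} are finite and nonzero at $P$. It fixes each point of $\cQ$, because multiplication by $m$ is \'etale.

So $\Gal(\Qb/\Q)$ acts on $\Sigma$ and $\cQ$ through the decomposition group. Let $F_0\subset F$ be the corresponding \'etale $\Q$-algebras, of degrees $D$ and $M$. The homomorphisms $\sigma_Q:F\to\Qb$ are indexed by $Q\in\cQ$, and there is an element $g(P)\in F^*$ with
\[
\sigma_Q(g(P))=g_Q(P)\qquad(Q\in\cQ).
\]

By a \emph{tower} we mean a sequence of field extensions of degree at most $9$. Call an integral ideal $\fc$ of $F$ \emph{admissible} if its exponents are less than $R$, its prime factors lie above $S$, and at most $M$ of these prime factors are prime to $6$.

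\begin{prop}\label{prop:fibre}
\textup{(i)} Each factor of $F_0$ embeds in a subfield of $\Q_S$ of degree $(sR)^{O(1)}$ that is reached from a member of $\cF$ by a tower. Each factor of $F$ embeds in $\Q_S$ and is reached from a factor of $F_0$ by a tower.

\textup{(ii)} All the fields in \textup{(i)} have root discriminant at most
\[
\rho=e^{O(s)}M^{8}.
\]

\textup{(iii)} We have $(g(P))=\fc\,\fa^R$ for an admissible ideal $\fc$ and a fractional ideal $\fa$.
\end{prop}

\begin{proof}
(i) The first assertion follows from (S3) and Lemma~\ref{lem:double}. The second holds because we divide repeatedly by $3$ on an elliptic curve with good reduction outside $2$.

(ii) Let $L\subset\Q_S$ have degree at most $M$ and be reached from $K$ by a tower. A ramification index $e$ of $L/K$ is at most $M$ and has no prime factor larger than $7$. The different has valuation at most $1+v(e)$ at the corresponding $v$ \cite[III, \S6]{Ser}. Hence
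\[
\log\rd(L)\le\log\rd(K)+\sum_{p\in S}\log p+4\log M.
\]
Apply this twice, and use that $\rd$ does not increase on passing to a subfield.

(iii) Let $v$ lie above a prime $p\ge5$, and write $Q$ and $\phi=mQ$ for the values of these points at $P$. We have $v(V(Q))\ne0$ exactly when $Q=A+Q'$ with $A\in E[2]$ and $Q'$ in the formal group at $v$. Let $a>0$ be the valuation of the parameter of $Q'$. Then $v(V(Q))$ equals $a$ if $A\ne0$, and $-3a$ if $A=0$. Now $\phi=A+mQ'$, and the parameter of $mQ'$ also has valuation $a$. Thus
\[
v(V(Q))\in\{0,\,v(V(\phi))\}.
\]
For good $v$ this is a multiple of $R$, by Lemma~\ref{lem:double}.

Moreover, $A$ is determined by $\phi$, and the $m^2$ division points of $\phi$ have distinct reductions. So at most $D$ of the numbers $g_Q(P)$ have nonzero valuation at $v$. Hence $g(P)$ has nonzero valuation at no more than $D$ primes of $F$ above $p$. Since $D\cdot\#S\le M$, reducing the exponents of $(g(P))$ modulo $R$ gives an admissible ideal.
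\end{proof}

\section{Step 4: Listing the Twists}\label{sec:twists}

We say that a quantity is \emph{within budget} if it is at most
\begin{equation}\label{eq:budget}
(M\rho)^{O(M)}=\exp\bigl(O(M(s+\log M))\bigr).
\end{equation}
In this section all number fields have degree at most $M$ and root discriminant at most $\rho$. They are stored with their rings of integers. Fields, ideals and elements will have descriptions of size $M^{O(1)}$. The arguments are of the standard kind found in \cite[\S\S5--6]{HWL}. We give them because the dependence on the degree matters.

\begin{lem}\label{lem:short}
Let $\fb$ be a fractional ideal in a field of degree $e$, and let $Y\ge1$. The elements of $\fb$ whose conjugates all have absolute value at most $Y(\Nm\fb)^{1/e}$ can be listed in time $(MY)^{O(e)}$.
\end{lem}

\begin{proof}
Scale the lattice $\fb$ by $(\Nm\fb)^{-1/e}$. Its nonzero vectors then have length at least $1$. By transference \cite{LLS}, the successive minima of the dual lattice are $O(e^2)$. Apply (d) to a rational approximation with $M^{O(1)}$ digits, to find $e$ independent dual vectors of length $O(e^2)$. An element that we seek is determined by its pairings with these vectors, and the pairings are integers of absolute value $O(e^{5/2}Y)$. Try all possibilities.
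\end{proof}

\begin{lem}\label{lem:fields}
Given a field $K$ and $e\le M$, the fields of degree $e$ and root discriminant at most $\rho$ that are reached from $K$ by a tower can be listed in time $(M\rho)^{O(e)}$.
\end{lem}

\begin{proof}
Let $K_1\subsetneq K_2$ be a step of such a tower, with degrees $e_1<e_2$ over $\Q$. Measure the integers of $K_2$ by their largest conjugate. The successive minima are at least $1$, and by Minkowski's second theorem their product is at most $\rho^{e_2/2}$. Since $e_1\le e_2/2$, the minimum of index $e_1+1$ is at most $\rho$. So $K_2\setminus K_1$ contains an integer whose conjugates are bounded by $\rho$.

After refining the tower, we may therefore assume that each step is generated by such an integer. Its minimal polynomial over $K_1$ has degree at most $9$, and integral coefficients with conjugates bounded by $(2\rho)^9$. Lemma~\ref{lem:short} lists these polynomials in time $(M\rho)^{O(e_1)}$. The discriminant of each has norm at most $(2\rho)^{O(e_1)}$, which we factor by trial division. We can then compute the new ring of integers by (c), and discard the field if its root discriminant exceeds $\rho$.

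The degrees at least double along the tower, so the exponents $O(e_1)$ add up to $O(e)$. A suitable combination of the generators with small integer coefficients is a primitive element, and gives a description of size $M^{O(1)}$.
\end{proof}

\begin{lem}\label{lem:selmer}
Let $L$ have degree $e$, and let $\fc$ be an integral ideal with $\log\Nm\fc\le M^{O(1)}$. In time $(M\rho)^{O(e)}$ one can list representatives, of height $M^{O(1)}$, for all classes $\gamma L^{*R}$ such that $(\gamma)\fc^{-1}$ is the $R$-th power of an ideal.
\end{lem}

\begin{proof}
For $q=1,2,4,\dots,R$ we construct a list of pairs $(\delta,\fb)$ with $(\delta)\fb^q=\fc$. It contains one pair for each class $\delta L^{*q}$ for which such a $\fb$ exists. The number of these classes is at most $q^e$ times the class number. The class number is at most the number of integral ideals of norm at most $\rho^{e/2}$, which is at most $\rho^e\zeta(2)^e$. So the list has length $(M\rho)^{O(e)}$. For $q=1$ it consists of $(1,\fc)$.

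Suppose that the list for $q$ is known, and let $(\gamma)\fa^{2q}=\fc$. Then $\gamma=\delta y^q$ for some listed pair $(\delta,\fb)$, and $(y)=\fb\fa^{-2}$. By Minkowski's theorem there is a nonzero $\alpha\in\fa$ such that all conjugates of $y'=y\alpha^2$ are bounded by $\rho(\Nm\fb)^{1/e}$. Indeed, the product of the bounds imposed on the conjugates of $\alpha$ is $\rho^{e/2}\Nm\fa$. We then have
\[
y'\in\fb,\qquad(y')=\fb\fe^2,\qquad\fe\text{ integral},\qquad(\Nm\fe)^2\le\rho^e.
\]
The pair $(\delta y'^q,\fe^{-1})$ represents $\gamma$ modulo $2q$-th powers.

So for each listed pair we enumerate the possible $y'$ by Lemma~\ref{lem:short}, and factor $(y')\fb^{-1}$ by trial division to see whether it is a square. We remove repetitions from the resulting list by factoring the polynomials $T^{2q}-\delta_1/\delta_2$ over $L$.

Every ideal $\fb$ that occurs is either $\fc$ or the inverse of an integral ideal of norm at most $\rho^{e/2}$. Hence $h(y')=O(\log\rho+\log\Nm\fc)$. The final elements $\delta$ have height at most $R$ times this bound.
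\end{proof}

\begin{prop}\label{prop:list}
Within budget one can compute a list of pairs $(F,\delta)$, each of size $M^{O(1)}$, where $F$ is an \'etale algebra of degree $M$ and $\delta\in F^*$, with the following property. For every $P\in\cP$, some listed $F$ can be identified with the algebra attached to $P$ in such a way that $g(P)\in\delta F^{*R}$.
\end{prop}

\begin{proof}
Use Lemma~\ref{lem:fields} to list the fields of degree $(sR)^{O(1)}$ in Proposition~\ref{prop:fibre}(i). Then list their subfields. Each subfield is generated by the coefficients of a monic divisor, over the field, of its defining polynomial. This gives at most $(M\rho)^{(sR)^{O(1)}}$ candidates for $F_0$, which is within budget by \eqref{eq:m}.

For each candidate choose degrees $e_i$ with sum $M$. For each $i$ choose a factor of $F_0$, and a field of degree $e_i$ above it by Lemma~\ref{lem:fields}. This gives at most $2^MD^M\prod_i(M\rho)^{O(e_i)}$ candidates for $F$.

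An algebra $F$ has at most $2M$ primes above $6$ and at most $M\cdot\#S$ primes above $S$. So it has at most
\[
R^{2M}(1+RM\cdot\#S)^M=M^{O(M)}
\]
admissible ideals, each with $\log\Nm\fc=O(RMs)$. For each of them apply Lemma~\ref{lem:selmer} to the factors of $F$, and take all combinations of the results. By Proposition~\ref{prop:fibre}(iii), the list has the required property.
\end{proof}

\section{Step 5: Computing the Points}\label{sec:points}

\subsection{From twists to plane curves}

\begin{prop}\label{prop:plane}
Within budget one can compute a list of irreducible polynomials $H\in\Z[x,T]$ with $\deg_TH\ge N$ that has the following property. If $P\in\cP$ and $h(x(P))\le n$, then
\[
H(x(P),t)=0
\]
for some $H$ in the list and some $t\in\Q$ with $h(t)\le nM^{c_2}$. The constant $c_2$ is absolute and does not depend on $c_1$.
\end{prop}

\begin{proof}
Eliminate $\lambda,z_0,\dots,z_k$ in turn by resultants, using division polynomials in the last step, and take the norm from $\Q(\iota)$. This gives a nonzero $G\in\Z[x,T]$ with $G(x,g_Q)=0$ for all $Q\in\cQ$. Each step along the chain multiplies the degrees and the size by at most a constant, so $G$ has size polynomial in $s$, $R$ and $m$. Remove from $G$ its factors in $\Z[x]$. Then $g_Q(P)$ is a root of the nonzero polynomial $G(x(P),T)$, and so
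\begin{equation}\label{eq:hg}
h(g_Q(P))\le nM^{O(1)}.
\end{equation}

\emph{Construction.} For each pair $(F,\delta)$ of Proposition~\ref{prop:list}, take a basis $\varepsilon_0,\dots,\varepsilon_{M-1}$ of $F$ of size $M^{O(1)}$. For each integer $0\le j\le M^2$, put $c=\sum_lj^l\varepsilon_l$. Form
\[
\Pi(T)=\prod_{(\eta_\sigma)}\Bigl(T-\sum_{\sigma:F\to\Qb}\sigma(c)\eta_\sigma\Bigr),
\]
where, independently for each $\sigma$, the element $\eta_\sigma$ runs with multiplicity through the roots of $G(x,\sigma(\delta)\eta^R)$. This polynomial lies in $\Q(x)[T]$ and has degree $(R\deg_TG)^M=M^{O(M)}$.

Let $p_l\in\Q(x)$ be the $l$-th power sum of the roots of $G$. The power sums of the roots $\vartheta$ of $\Pi$ are given by the identity of formal series
\[
\sum_\vartheta e^{\vartheta u}=\Nm_{F/\Q}\Bigl(R\sum_{l\ge0}p_l\,(c^R/\delta)^l\frac{u^{Rl}}{(Rl)!}\Bigr).
\]
With Newton's identities, this computes $\Pi$ in time $M^{O(M)}$. Clear denominators, factor the result by (a), and keep the factors of degree at least $N$ in $T$.

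\emph{Correctness.} Let $P\in\cP$, and write $g(P)=\delta y^R$ with $(F,\delta)$ in the list and $y\in F^*$. For each $Q\in\cQ$ choose $\eta_Q\in\cK$ with
\[
\eta_Q^R=g_Q/\sigma_Q(\delta),\qquad\eta_Q(P)=\sigma_Q(y).
\]
Then $\theta=\sum_Q\sigma_Q(c)\eta_Q$ is a root of $\Pi$, and
\[
t=\theta(P)=\Tr_{F/\Q}(cy)\in\Q.
\]
By \eqref{eq:hg} and the bounds for $c$ and $\delta$, we have $h(t)\le nM^{O(1)}$. It remains to show that, for some $j$, the element $\theta$ has degree at least $N$ over $\Q(x)$. Its minimal polynomial is then the required $H$.

Let $\Delta$ be the Galois group of the Kummer extension in Proposition~\ref{prop:degree}. Each $\eta_Q$ is an eigenvector for $\Delta$. Partition $\cQ$ according to the eigencharacter. The sum of the terms of $\theta$ in one part has the value $\sum\sigma_Q(c)\sigma_Q(y)$ at $P$. Since the $\sigma_Q$ are linearly independent, this value is a nonzero polynomial in $j$ of degree less than $M$. There are at most $M$ parts, so for some $j\le M^2$ all of these sums are nonzero.

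For that $j$, an element of $\Delta$ fixing $\theta$ lies in the kernel of all the eigencharacters, and is therefore trivial. So $\theta$ has degree $\#\Delta\ge N$ over $\Omega$, and hence degree at least $N$ over $\Q(x)$.
\end{proof}

\subsection{Small points on a curve of large degree}

The following is the form of the method of Coppersmith, Elkies and Heath-Brown that we need.

\begin{lem}\label{lem:copper}
Let $H\in\Z[x,T]$ be irreducible, with $B=\deg_TH\ge2$. In time polynomial in the size of $H$, one can compute a finite subset of $\Q$ that contains $x_0$ for every rational zero $(x_0,t_0)$ of $H$ with $h(x_0),h(t_0)\le B$.
\end{lem}

\begin{proof}
Write $H_T=\partial H/\partial T$. If $H_T(x_0,t_0)=0$, then $x_0$ is a root of the nonzero polynomial $\Res_T(H,H_T)$.

Otherwise, consider the primes that divide the numerator of $H_T(x_0,t_0)$ or the denominator of $x_0$ or $t_0$. Their number is bounded by an explicit polynomial $W$ in the size of $H$. We run through the first $W+1$ primes $p>1000$. For each we run through the pairs $0\le\bar x,\bar t<p$ at which $H$ vanishes modulo $p$ and $H_T$ does not. For one of these choices, $(x_0,t_0)$ reduces to $(\bar x,\bar t)$.

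By Hensel's lemma there is $\varphi\in\Z_p[[u]]$ with $H(\bar x+u,\varphi(u))=0$ and $\varphi(0)\equiv\bar t\pmod p$. We have $t_0=\varphi(x_0-\bar x)$. Put $L=B^2$. Consider the polynomials $\Psi\in\Z[x,T]$ of degree less than $B$ in each variable such that, for $0\le j<L$, the coefficient of $u^j$ in $\Psi(\bar x+u,\varphi(u))$ is divisible by $p^{L-j}$. They form a subgroup of $\Z^L$ of index at most $p^{L(L+1)/2}$. By (b) we find such a $\Psi\ne0$ whose coefficient vector has length at most $2^{L/4}p^{(L+1)/2}$.

Multiply $\Psi(x_0,t_0)$ by the $(B-1)$-th powers of the denominators of $x_0$ and $t_0$. The result is an integer divisible by $p^L$. Its absolute value is at most
\[
B\,2^{L/4}p^{(L+1)/2}e^{2L}\le(\sqrt2\,e^2)^Lp^{5L/8}<p^L .
\]
Hence $\Psi(x_0,t_0)=0$. Since $H$ is irreducible and $\deg_T\Psi<B$, the polynomials $H$ and $\Psi$ are coprime. Eliminating $T$ gives a nonzero polynomial in $x$ that vanishes at $x_0$. We output the rational roots of all the polynomials obtained.
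\end{proof}

\section{The Running Time}\label{sec:time}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:general}]
Compute a seed by Proposition~\ref{prop:seed}. The rational roots of $f$, or the finitely many points removed in part (ii) of that proposition, are treated directly. Put
\[
k=\max\Bigl(1,\Bigl\lfloor\frac{\log_2\log n}{12c_1}\Bigr\rfloor\Bigr),
\]
so that $k\gg\log\log n$ and $R^{6c_1}=O(\sqrt{\log n})$. Carry out Step~2. Let $m$ be the least power of $3$ that satisfies \eqref{eq:m} and
\begin{equation}\label{eq:m2}
kD'm^2\ge4\log_2n .
\end{equation}
Since $M\le m^3$ and $c_1$ is large,
\[
N=2^{kD'm^2/2}\ge n\,2^{m^2/4}\ge nM^{c_2}.
\]
Apply Lemma~\ref{lem:copper} to each polynomial of Proposition~\ref{prop:plane}. The resulting set contains $x(P)$ for every $P\in\cP$ such that $x(P)$ has at most $n$ digits. For each value with at most n digits in this set, compute the rational points above it. The algorithm is thus correct for every $n$. Once the seed is known, it runs within the budget \eqref{eq:budget}.

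It remains to bound $M$. By minimality, $m/3$ violates \eqref{eq:m} or \eqref{eq:m2}. In the first case
\[
M\le m^3\le27(sR)^{3c_1}\le s^{O(1)}+O(\sqrt{\log n}).
\]
In the second case $M=Dm^2\le36\,(D/D')\,k^{-1}\log_2n$. For $k\ge k_0$, Proposition~\ref{prop:classes} gives $D/D'=O(1)$. So in both cases
\[
M\le s^{O(1)}+O\Bigl(\frac{\log n}{\log\log n}\Bigr).
\]
According to which term is larger, the budget is at most $\exp(s^{O(1)})$ or at most $n^{O(1+s/\log\log n)}$.

In Theorem~\ref{thm:main} the integer $k_0$ is absolute. If $k<k_0$, then $n=O(1)$ and $M\le s^{O(1)}$. This proves the first bound of that theorem for all $n$. The factor $n^{\kappa s/\log\log n}$ is at most $n^\kappa$ if $\log\log n\ge s$, and at most $\exp(\kappa se^s)$ otherwise. This proves the second bound.

In Theorem~\ref{thm:general}, the numbers $s$ and $k_0$ and the time needed to find the seed depend only on $X$ and $x$. The same estimates give the bound $c(X,x)n^{O(1)}$, the finitely many $n$ with $k<k_0$ being absorbed in the constant.
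\end{proof}

\section{Examples and Limitations}

The simplest seed occurs on a diagonal quartic $ax^4+by^4=1$ with $a,b\in\Z\setminus\{0\}$. Take $\lambda=ax^4$, let $S$ be the set of primes dividing $6ab$, and let $\cF=\{\Q\}$. Both $\lambda$ and $\lambda-1=-by^4$ are $4$-divisible at every rational point with $xy\ne0$. By Poonen's theorem, Theorem~\ref{thm:general} applies with one and the same exponent to all twisted Fermat curves of degree at least $4$ and to all curves $y^e=f(x)$ of genus at least $2$.

Theorem~\ref{thm:main} also shows what a very weak effective form of the Mordell conjecture would give. Suppose that $h(x)\le\exp(s^c)$ for all rational points on all the curves of Theorem~\ref{thm:main}, for some constant $c$. Then the rational points of these curves can be determined in time $\exp(s^{O_c(1)})$. A direct search up to that bound takes doubly exponential time.

We prove no such height bound, so the algorithm does not decide whether there are further points with more than $n$ digits. Nor does it find generators of the Mordell--Weil group. We have not optimised $\kappa$, and we do not claim that the algorithm is practical. Finally, we do not know whether every curve of genus at least $2$ over $\Q$ lies over a hyperelliptic curve. If so, Theorem~\ref{thm:general} applies to all of them.

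\end{document}
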